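\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Av}{Av}

\begin{document}
\title[Inverse Kac-Ward operator and the planar spin glass]
{The inverse Kac-Ward operator and the absence of incongruent states in the planar Edwards-Anderson spin glass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Edwards-Anderson spin glass on $\Z^2$ with Gaussian couplings has no incongruent Gibbs states at any positive temperature. Almost surely, the influence of the boundary conditions on even correlations vanishes on all but a negligible fraction of a large box. This holds uniformly over all boundary conditions, including those that depend on the couplings. For arbitrary non-constant i.i.d.\ couplings, the $\pm J$ model among them, we prove that there is no replica symmetry breaking in the link overlap. The main new observation is that every Gibbs state defines an inverse of the Kac-Ward operator, and that the inverses defined by two jointly stationary pure states differ by a matrix of rank at most two.
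\end{abstract}

\maketitle

\section*{Introduction}
The Edwards-Anderson spin glass \cite{EA} is the nearest-neighbour Ising model with independent random couplings of both signs. The central question about it is how many equilibrium states it has. Parisi's theory of replica symmetry breaking \cite{Parisi} suggests that at low temperatures there are infinitely many pure states, which differ from one another on a positive fraction of the edges. Huse and Fisher \cite{HF,FH} called such states \emph{incongruent} and argued that they do not occur in finite dimensions. In the plane this prediction is widely believed. It is hard to prove because the model has no correlation inequalities, and because its states might depend chaotically on the couplings and on the volume.

The rigorous theory rests on the metastates of Aizenman and Wehr \cite{AW} and of Newman and Stein \cite{NS97}. At zero temperature, Newman and Stein \cite{NS01} showed that two ground states drawn from a planar metastate are separated by at most one domain wall. Arguin, Damron, Newman and Stein \cite{ADNS} proved uniqueness of the metastate ground state pair in the half-plane. At positive temperature, Arguin, Newman, Stein and Wehr \cite{ANSW} showed that two planar metastates cannot have different averaged edge correlations. Stochastic stability \cite{AC} rules out mixtures of finitely many incongruent states \cite{AD,ArCh}. These results leave room for infinitely many incongruent states with a common average, which is what the mean-field theory suggests. More recently, Newman and Stein \cite{NS24} put forward an argument against incongruent states in planar metastates, based on the fluctuations of free energy differences. To our knowledge, it concerns continuous couplings and boundary conditions chosen independently of them. We have not verified that argument, and we do not use it.

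On the other hand, a planar Ising model is Pfaffian whatever the signs of its couplings \cite{KW,Fisher}. For spin glasses this has mostly served as a computational tool (see \cite{Liu} for a recent example). Lis \cite{Lis} identified the inverse of the Kac-Ward operator on a finite planar graph with the fermionic observable, for all positive edge weights. In the low-temperature expansion, weights larger than one correspond to negative couplings, so the identity covers spin glasses. It is also shown in \cite{Lis} that on an infinite graph a bounded inverse may fail to exist. Our starting point is that inverses in the sense of matrices always exist, one for each Gibbs state, and that they can be compared.

Let the couplings be Gaussian, with any mean, and let the temperature be positive. We prove that there is a Gibbs measure $\mu_J$ such that, almost surely, for every even local function $f$ with translates $f_x$,
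\[
\lim_{n\to\infty}\ \sup_{\xi}\ \frac{1}{|\Lambda_n|}\sum_{x\in\Lambda_n}\big|\mu^{\xi}_{n}(f_x)-\mu_J(f_x)\big|=0 .
\]
Here $\mu_n^\xi$ is the Gibbs measure in the box $\Lambda_n$ with boundary condition $\xi$. Thus no two Gibbs measures are incongruent. The measure $\mu_J$ is extremal or is the average of two extremal measures related by the spin flip. It is also the limit in probability of the measures on tori. For any non-constant law of the couplings, continuous or not, we prove that metastates are concentrated on states that are pure up to the spin flip.

The text is divided into three parts. Section~\ref{sec:KW} is deterministic. We attach an inverse Kac-Ward operator to every Gibbs state, and we state that two such inverses differ by a matrix of rank at most two if the states are separated by at most one infinite domain wall. This forces linear relations between the correlations of any three bonds. Section~\ref{sec:EA} contains the results on the spin glass. The relations imply that stationary pure states form totally bounded families, and this is what excludes the scenarios with infinitely many states. The proofs of the theorems are collected in Section~\ref{sec:proofs}. Besides the Pfaffian structure they use four known ideas: the Burton-Keane theorem \cite{BK}, stochastic stability, the Imry-Ma argument \cite{IM,AW}, and Hu's covariance inequality for convex functions \cite{Hu}.

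Let us also say what is not proved. We do not treat zero temperature. We do not decide whether the spin-flip symmetry is broken, and we do not exclude Gibbs states that differ along domain walls of zero density. For discrete couplings we obtain purity but not uniqueness.

\section{The Kac-Ward operator and Gibbs states}\label{sec:KW}
Let $E$ be the edge set of $\Z^2$, let $\Lambda_n=\Z^2\cap[-n,n]^2$, and let $E_n$ be the set of edges with both endpoints in $\Lambda_n$. For $\sigma\in\{\pm1\}^{\Z^2}$ and $e=\{x,y\}$, we call $\eps_e=\sigma_x\sigma_y$ a \emph{bond variable}. In this section the couplings $J\in\R^E$ are fixed and arbitrary. The Hamiltonian is $-\sum_e J_e\eps_e$, the inverse temperature being absorbed into~$J$.

\subsection{States}
A function is \emph{even} if it is invariant under the flip $\sigma\mapsto-\sigma$. A \emph{state} is a flip-invariant Gibbs measure. It is determined by the law of the bond variables, and we write $m_e(\Gamma)=\Gamma(\eps_e)$. A state is \emph{pure} if it is the average of an extremal Gibbs measure and its flip.

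We need some standard facts \cite[Chapter 7]{Georgii}. Pure states are the extreme points of the set of states. Each state has a unique decomposition $\Gamma=\int\alpha\,\nu_\Gamma(d\alpha)$ into pure states. Under a pure state $\alpha$ the bond variables have a trivial tail, and for every even local $f$,
\begin{equation}\label{eq:cluster}
\sup_{\varphi}|\alpha(f\varphi)-\alpha(f)\alpha(\varphi)|\to0\qquad\text{as }R\to\infty,
\end{equation}
where $\varphi$ ranges over the even functions of the spins outside $\Lambda_R$ with $|\varphi|\le1$.

For a finitely supported $h\in\R^E$, put
\[
\Gamma^h(f)=\Gamma(fe^{h\cdot\eps})/\Gamma(e^{h\cdot\eps}).
\]
This maps the states for $J$ bijectively to the states for $J+h$, and it preserves purity. The decomposition of $\Gamma^h$ is the image under $\alpha\mapsto\alpha^h$ of the measure $\alpha(e^{h\cdot\eps})\,\nu_\Gamma(d\alpha)/\Gamma(e^{h\cdot\eps})$. By \eqref{eq:cluster}, for pure $\alpha$,
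\begin{equation}\label{eq:local}
m_e(\alpha^h)-m_e(\alpha)\to0\qquad\text{as }e\to\infty .
\end{equation}

\subsection{The Kac-Ward operator in antisymmetric form}
Add to each face of $\Z^2$ its diagonal in the direction $(1,1)$, with coupling zero. The result is a triangular lattice, whose dual is a hexagonal lattice $H$. The \emph{Fisher graph} $F$ has the directed edges of $H$ as its vertices. Two of them are joined by a \emph{long} edge if they are the two orientations of one edge, and by a \emph{short} edge if they have the same tail. Thus $F$ arises from $H$ by replacing each vertex with a triangle. The long edge dual to $e$ has weight $e^{2J_e}$, and short edges have weight one.

Orient the triangles clockwise, and orient the long edges from one bipartite class of $H$ to the other. Every face then has three clockwise edges. Let $K(u,v)=-K(v,u)$ be the weight of the edge $uv$ if it is oriented from $u$ to $v$, and let $K$ vanish on non-adjacent pairs. Up to reversing the edges in the row index and multiplying by diagonal matrices, $K$ is the Kac-Ward operator of $H$ with weights $e^{-2J_e}$, see \cite{CCK}. Only the definition of $K$ will be used.

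Given $\sigma$, take the long edges dual to the edges with $\eps_e=1$. They extend uniquely, by short edges, to a perfect matching $M$ of $F$. This is a bijection between spin configurations modulo the flip and perfect matchings \cite{Fisher}. For a finite vertex set $W$, let $\Pb_W$ be the law on the perfect matchings of $W$ that is proportional to the product of the weights. The Gibbs property says the following. Given the edges of $M$ that are not contained in a fixed finite set, the rest of $M$ has law $\Pb_W$, where $W$ is the set of vertices left uncovered.

Call a finite vertex set $W$ \emph{admissible} if it has a perfect matching and its complement in $F$ is connected. No cycle in such a set surrounds a vertex outside it. By Kasteleyn's theorem \cite{Kasteleyn}, all perfect matchings of $W$ therefore enter $\Pf K_W$ with the same sign, where $K_W$ is the restriction of $K$ to $W$. In particular we can define
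\[
G_W=-K_W^{-1}.
\]
For plus boundary conditions this is, after the change of basis mentioned above, the fermionic generating function of \cite{Lis}.

If $G$ is an antisymmetric matrix and $U$ is a tuple of indices of even length, we write $G[U]$ for the Pfaffian of the corresponding submatrix. The usual formula for local statistics (see \cite{Kenyon}) reads
\begin{equation}\label{eq:stat}
\Pb_W(u_1v_1,\dots,u_kv_k\in M)=G_W[u_1,v_1,\dots,u_k,v_k]\prod_{i=1}^kK(u_i,v_i).
\end{equation}

\subsection{The inverse operator of a state}
Let $B_n$ be the set of vertices of $F$ that lie inside the square $[-n,n]^2$. Let $B_n(M)$ be the set of those that $M$ matches within $B_n$. The next lemma says that fermionic correlations are expectations of local functions that do not depend on the domain.

\begin{lemma}\label{lem:obs}
If $W\supset B_n$ is admissible and $U$ is an even tuple in $B_{n-1}$, then
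\[
G_W[U]=\Ex_W\big(G_{B_n(M)}[U]\big).
\]
\end{lemma}
\begin{proof}
We work in the exterior algebra with generators $\psi_v$. Put
\[
A_W=\tfrac12\sum_{u,v\in W}K(u,v)\psi_u\psi_v,
\]
and let $[\,\cdot\,]_W$ be the coefficient of the ordered product of all generators in $W$. By Wick's formula, $[\psi_Ue^{A_W}]_W=G_W[U]\Pf K_W$.

Write $B=B_n$, and expand the second factor in $e^{A_W}=e^{A_B}e^{A_W-A_B}$. This gives
\[
[\psi_Ue^{A_W}]_W=\sum_\zeta c_\zeta\,[\psi_Ue^{A_{B\setminus\zeta}}]_{B\setminus\zeta}.
\]
Here $\zeta$ runs over the even sets of vertices of $B$ whose long edge leaves $B$, and $c_\zeta$ does not depend on $U$. Every $B\setminus\zeta$ is admissible, because some spin configuration has $\eps_e=1$ on exactly those boundary edges of the square that correspond to $\zeta$. Hence the term indexed by $\zeta$ equals $c_\zeta\Pf(K_{B\setminus\zeta})\,G_{B\setminus\zeta}[U]$. The product $c_\zeta\Pf K_{B\setminus\zeta}$ is the part of $\Pf K_W$ that comes from the matchings with $B(M)=B\setminus\zeta$. All signs being equal, it is $\Pb_W(B(M)=B\setminus\zeta)\Pf K_W$.
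\end{proof}

For a state $\Gamma$ we define
\[
G^\Gamma(u,v)=\Gamma\big(G_{B_n(M)}(u,v)\big),\qquad u,v\in B_{n-1}.
\]
By the lemma and the Gibbs property, this does not depend on $n$. The matrix $G^\Gamma$ is an affine function of $\Gamma$, and it satisfies $KG^\Gamma=-\mathrm{Id}$. For a long edge $uv$ dual to $e$,
\begin{equation}\label{eq:diag}
1+m_e(\Gamma)=2K(u,v)G^\Gamma(u,v).
\end{equation}

The lemma also shows that $G_{B_n(M)}[U]$ is a reverse martingale in $n$. Under a pure state $\alpha$ its limit is constant. Therefore $G_{B_n(M)}\to G^\alpha$ entrywise almost surely, and
\begin{equation}\label{eq:wick}
\alpha\big(G_{B_n(M)}[U]\big)=G^\alpha[U]\qquad\text{for }U\subset B_{n-1}.
\end{equation}
It follows that \eqref{eq:stat} holds with $\alpha$ and $G^\alpha$ in place of $\Pb_W$ and $G_W$.

\subsection{Comparison of two states}
For two spin configurations, consider the edges of $H$ across which their bond variables differ. These edges form disjoint cycles and bi-infinite paths, called \emph{domain walls}. The domain walls correspond to the components of the symmetric difference of the two matchings.

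\begin{theorem}\label{thm:rank}
Let $\alpha$ and $\alpha'$ be pure states for the same couplings. Suppose that $\alpha\otimes\alpha'$-almost surely there is at most one infinite domain wall. Then $G^\alpha-G^{\alpha'}$ has rank at most two.
\end{theorem}

The proof is in Section~\ref{sec:proofrank}. To draw a conclusion, regard antisymmetric matrices as bivectors. The numbers $G[U]$ are then the coefficients of $\exp G$, and $D$ has rank at most two if and only if $D\wedge D=0$. In that case
\begin{equation}\label{eq:affine}
\exp(G+D)=\exp(G)\wedge(1+D).
\end{equation}

\begin{corollary}\label{cor:three}
Let $\alpha_1,\dots,\alpha_N$ be pure states such that all differences $G^{\alpha_i}-G^{\alpha_j}$ have rank at most two. For any distinct edges $e_1,e_2,e_3$, the $N\times8$ matrix with entries
\[
\alpha_j\Big(\prod_{i\in I}\eps_{e_i}\Big),\qquad 1\le j\le N,\quad I\subset\{1,2,3\},
\]
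has rank at most six.
\end{corollary}
\begin{proof}
Restrict all matrices to the six endpoints of the three long edges, and put $D_j=G^{\alpha_j}-G^{\alpha_1}$. Since $D_i$, $D_j$ and $D_i-D_j$ have square zero, $D_i\wedge D_j=0$. The nonzero $D_j$ therefore represent planes in $\R^6$, any two of which share a line. Such planes either all contain a common line or all lie in a three-dimensional subspace. So the $D_j$ span a space of dimension at most five. By \eqref{eq:stat} and \eqref{eq:affine}, the $j$th row is the image of $(1,D_j)$ under a fixed linear map.
\end{proof}

\section{The Edwards-Anderson model}\label{sec:EA}
From now on the couplings are random. All our hypotheses on their law are invariant under scaling, so the results hold at every positive temperature.

\subsection{Stationary states}
A family of random objects is \emph{stationary} if its joint law is invariant under the translations of $\Z^2$. A \emph{stationary state} is a stationary pair $(J,\Gamma)$ in which $\Gamma$ is a state for $J$. We write $\Av_n$ for the average over $e\in E_n$.

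Let $(J,\alpha)$ be stationary with $\alpha$ pure. Let $e_1,\dots,e_k$ be uniform edges of $E_n$, independent of each other and of $(J,\alpha)$. Then
\begin{equation}\label{eq:factor}
\Ex\big|\alpha(\eps_{e_1}\cdots\eps_{e_k})-m_{e_1}(\alpha)\cdots m_{e_k}(\alpha)\big|\to0\qquad\text{as }n\to\infty.
\end{equation}
Indeed, when the edges are far apart, the difference is at most a sum of $k$ suprema as in \eqref{eq:cluster}, centred at the edges $e_i$. Their expectations are small by stationarity and bounded convergence.

Incongruence is measured by the translation-invariant pseudometric
\[
d(\alpha,\alpha')=\limsup_{n\to\infty}\Av_n|m_e(\alpha)-m_e(\alpha')|.
\]
Our first result does not require independence of the couplings.

\begin{theorem}\label{thm:compact}
For every $r>0$ there is an $N=N(r)$ with the following property. If $(J,\alpha_1,\dots,\alpha_N)$ is stationary and the $\alpha_j$ are pure states for $J$, then almost surely $d(\alpha_i,\alpha_j)<r$ for some $i\ne j$.
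\end{theorem}
This is proved in Section~\ref{sec:proofcompact}.

\subsection{Replica symmetry}
In the rest of the paper the couplings are i.i.d. For a finite set $S\subset E$, let $J_S$ be the vector that agrees with $J$ on $S$ and vanishes elsewhere. A \emph{metastate} \cite{AW,NS97} is a stationary state such that, for every finite $S$,
\begin{equation}\label{eq:meta}
J_S\quad\text{is independent of}\quad\big(J-J_S,\ \Gamma^{-J_S}\big).
\end{equation}

Take a Gibbs measure in $\Lambda_n$ with any boundary condition, which may depend on $J$. Symmetrize it under the flip, and translate it together with the couplings by an independent uniform vector of $\Lambda_n$. The resulting laws are tight, and every subsequential limit is a stationary state. If the boundary conditions are periodic, free, or fixed independently of $J$, then the limit is a metastate. This is because the finite-volume version of $\Gamma^{-J_S}$ does not depend on $J_S$, and $(J,\Gamma)\mapsto\Gamma^{-J_S}$ is continuous. In particular, metastates exist.

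\begin{theorem}\label{thm:pure}
Suppose that the couplings are i.i.d.\ and not almost surely constant. In every metastate, $\Gamma$ is almost surely pure.
\end{theorem}
The proof occupies Section~\ref{sec:proofpure}.

\subsection{Uniqueness}
We say that the couplings \emph{have a Gaussian component} if $J_e$ is the sum of an integrable random variable and an independent non-degenerate Gaussian one. Our main result is the following.

\begin{theorem}\label{thm:unique}
Suppose that the couplings are i.i.d.\ and have a Gaussian component. There is a measurable map $J\mapsto\mu_J$, with $\mu_J$ almost surely a pure state for $J$, such that every stationary state satisfies $\Gamma=\mu_J$ almost surely.
\end{theorem}
It is proved in Section~\ref{sec:proofunique}.

We now translate the theorems to finite volume. Let $\mu_n^\xi$ and $\mu_n^{\mathrm{per}}$ be the Gibbs measures in $\Lambda_n$ with boundary condition $\xi$ and with periodic boundary conditions. The \emph{link overlap} of two independent samples from a finite-volume measure is
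\[
Q_n=\Av_n\eps_e(\sigma)\eps_e(\sigma').
\]

\begin{corollary}\label{cor:main}
\emph{(i)} Under the assumptions of Theorem~\ref{thm:pure}, let the boundary conditions be periodic, free, or fixed independently of $J$. Then the variance of $Q_n$ given $J$ tends to zero in mean.

\emph{(ii)} Under the assumptions of Theorem~\ref{thm:unique}, almost surely, for every even local function $f$,
\[
\delta_n:=\sup_\xi\frac1{|\Lambda_n|}\sum_{x\in\Lambda_n}\big|\mu_n^\xi(f_x)-\mu_J(f_x)\big|\longrightarrow0 .
\]
In particular, almost surely $d(\mu,\mu')=0$ for all Gibbs measures $\mu$ and $\mu'$. Moreover, $\mu_n^{\mathrm{per}}(f)\to\mu_J(f)$ in probability. For every choice of boundary conditions, $Q_n$ converges in probability to the same constant.
\end{corollary}
\begin{proof}
(i) Pass to a subsequence along which the translated measures converge to $(J,\Gamma)$. Up to an error $O(\ell/n)$, the overlap $Q_n$ is an average of translates of $Q_\ell$. By convexity of the variance, the upper limit of its expected variance is at most $\Ex\operatorname{Var}_{\Gamma\otimes\Gamma}Q_\ell$. Since $\Gamma$ is pure, this tends to zero as $\ell\to\infty$ by \eqref{eq:factor}.

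(ii) Choose a maximizing $\xi=\xi(J)$. By Theorem~\ref{thm:unique}, the translated pairs converge in law to $(J,\mu_J)$. The law of the couplings does not depend on $n$, and $\mu_J(f)$ can be approximated in $L^1$ by continuous functions of $J$. Hence $\Ex\delta_n\to0$.

Now tile $\Lambda_n$ by translates of $\Lambda_\ell$. By the Gibbs property and convexity, $\delta_n$ is at most the average of the corresponding translates of $\delta_\ell$, up to an error $O(\ell/n)$. The ergodic theorem gives $\limsup_n\delta_n\le\Ex\delta_\ell$ almost surely, and we let $\ell\to\infty$. It suffices to consider countably many $f$, namely the products of spins.

On the torus, the periodically extended pair is already stationary, so no random translation is needed. This gives the convergence of $\mu_n^{\mathrm{per}}(f)$. Finally, the argument of (i) now applies to all boundary conditions. The mean of $Q_n$ given $J$ converges in probability to $\lim_n\Av_n m_e(\mu_J)^2$, which is constant by ergodicity.
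\end{proof}

\section{Proofs of main results}\label{sec:proofs}
\subsection{Proof of Theorem~\ref{thm:rank}}\label{sec:proofrank}
\subsubsection*{Domains that almost coincide}
\begin{lemma}\label{lem:two}
If $W$ and $W'$ are admissible, then the restriction of $G_W-G_{W'}$ to $W\cap W'$ has rank at most $|W\triangle W'|$.
\end{lemma}
\begin{proof}
Let $y$ be supported on $W\cap W'$, and extend $z=K_W^{-1}y$ by zero. If $z$ vanishes on $W\setminus W'$ and $Kz$ vanishes on $W'\setminus W$, then also $z=K_{W'}^{-1}y$. These are $|W\triangle W'|$ linear conditions on $y$.
\end{proof}

\subsubsection*{Exploration of the domain walls}
\begin{proof}[Proof of Theorem~\ref{thm:rank}]
We must show that $(G^\alpha-G^{\alpha'})[S]=0$ for every tuple $S$ of four vertices. Choose $n$ with $S\subset B_{n-1}$, and put
\[
\Theta(M,M')=\big(G_{B_n(M)}-G_{B_n(M')}\big)[S].
\]
This is a bounded function. For any antisymmetric $G$ and $G'$, the Pfaffian $(G-G')[S]$ is a sum of the products $G[U]\,G'[S\setminus U]$ with universal signs. Hence Lemma~\ref{lem:obs} and \eqref{eq:wick} give
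\begin{equation}\label{eq:theta}
(\Ex_W\otimes\Ex_{W'})(\Theta)=(G_W-G_{W'})[S],\qquad(\alpha\otimes\alpha')(\Theta)=(G^\alpha-G^{\alpha'})[S]
\end{equation}
for all admissible $W,W'\supset B_n$.

Sample $(M,M')$ from $\alpha\otimes\alpha'$, and take $N>n+1$. Reveal all edges of $M$ and $M'$ that have an endpoint outside $B_N$. At any stage, let $W$ and $W'$ be the sets of vertices not covered by the revealed edges of $M$ and $M'$ respectively. As long as $W\triangle W'$ has a vertex outside $B_{n+1}$, take the first such vertex $v$ in a fixed order. If $v\in W\setminus W'$, reveal its edge in $M$. Otherwise reveal its edge in $M'$. No revealed edge meets $B_n$. The following properties hold initially and are preserved by each step.
\begin{itemize}
\item[(a)] The $M'$-partner of a vertex of $W\setminus W'$ lies outside $W$. The $M$-partner of a vertex of $W'\setminus W$ lies outside $W'$.
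\item[(b)] The complements of $W$ and $W'$ are connected.
\item[(c)] The vertices of $W\triangle W'$ are joined to the complement of $B_N$ by edge-disjoint paths of revealed edges of $M\triangle M'$.
\end{itemize}
To see this, suppose that we reveal the edge $vv'\in M$ at a vertex $v\in W\setminus W'$. By (a), this edge is not in $M'$, and $v$ is adjacent to the complement of $W$. So removing $v$ and $v'$ from $W$ preserves (b). If $v'\in W'$, then $v'$ replaces $v$ in $W\triangle W'$, it satisfies (a), and the path of $v$ is prolonged by one edge. If $v'\notin W'$, then both $v$ and $v'$ leave $W\triangle W'$.

When the procedure stops, $W$ and $W'$ are admissible, they contain $B_n$, and $W\triangle W'\subset B_{n+1}$. By the Gibbs property, the unrevealed edges have conditional law $\Pb_W\otimes\Pb_{W'}$. If $|W\triangle W'|\le2$, then the conditional expectation of $\Theta$ vanishes by \eqref{eq:theta} and Lemma~\ref{lem:two}. Therefore
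\[
\big|(G^\alpha-G^{\alpha'})[S]\big|\le\|\Theta\|_\infty\,(\alpha\otimes\alpha')\big(|W\triangle W'|>2\big).
\]

By assumption, $M\triangle M'$ consists of cycles and at most one bi-infinite path. For large $N$, the set $B_N$ contains all cycles that meet $B_{n+1}$. It also contains the part of the path between its first and last visit to $B_{n+1}$. Then (c) gives $|W\triangle W'|\le2$. So the last probability tends to zero as $N\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:compact}}\label{sec:proofcompact}
\subsubsection*{Counting infinite domain walls}
\begin{lemma}\label{lem:BK}
If $(J,\alpha,\alpha')$ is stationary and $\alpha,\alpha'$ are pure states for $J$, then almost surely $G^\alpha-G^{\alpha'}$ has rank at most two.
\end{lemma}
\begin{proof}
Sample $(\sigma,\sigma')$ from $\alpha\otimes\alpha'$, and regard $(\sigma_x\sigma'_x)$ as a stationary site percolation on the triangular lattice. Given $J$, the two states and all the other spins, $\sigma_x$ takes each value with positive probability. So the percolation has finite energy. By the Burton-Keane theorem (\cite{BK}, \cite[Section 7.3]{LP}), it has almost surely at most one infinite cluster of each sign.

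An infinite domain wall has an infinite cluster on each of its sides, and no cluster crosses it. Two infinite walls would thus give three distinct infinite clusters. So there is at most one, and Theorem~\ref{thm:rank} applies.
\end{proof}

\subsubsection*{A consequence of Ramsey's theorem}
For $x,y,z\in[-1,1]^N$, consider the $N\times8$ matrix whose $j$th row is
\[
(1,\ x_j,\ y_j,\ z_j,\ x_jy_j,\ x_jz_j,\ y_jz_j,\ x_jy_jz_j).
\]
Call a probability measure $\rho$ on $[-1,1]^N$ \emph{thin} if all $8\times8$ minors of this matrix vanish for $\rho^{\otimes3}$-almost every $(x,y,z)$.

\begin{lemma}\label{lem:ramsey}
For every $r>0$ there is an $N$ such that every thin measure $\rho$ on $[-1,1]^N$ satisfies $\int|x_i-x_j|\,d\rho<r$ for some $i\neq j$.
\end{lemma}
\begin{proof}
Suppose that there are counterexamples for all $N$. Fix $k$. For each $l\le k$, split the compact metric space of probability measures on $[-1,1]^l$ into finitely many sets of diameter less than $1/k$. Colour each increasing $l$-tuple of indices by the set that contains the corresponding marginal of the counterexample. By Ramsey's theorem, for large $N$ there are $k$ indices on which all these colourings are constant.

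Take the marginal on these indices, and let $k\to\infty$ along a subsequence. In the limit we obtain a random sequence $X$ all of whose subsequences have the same law. By the theorems of Ryll-Nardzewski and de Finetti \cite[Theorem 1.1]{Kallenberg}, $X$ is conditionally i.i.d.\ with a random law $\lambda_X$. Thinness and the inequality $\Ex|X_1-X_2|\ge r$ pass to the limit, since both are expressed by integrals of continuous functions. In particular, $\lambda_X$ is not a point mass with positive probability.

Let $Y$ and $Z$ be independent copies of $X$, and condition on $\lambda_X,\lambda_Y,\lambda_Z$. If none of these is a point mass, then the eight monomials above are linearly independent in $L^2(\lambda_X\otimes\lambda_Y\otimes\lambda_Z)$. The rows of the matrix are i.i.d. Hence the expected square of an $8\times8$ minor is $8!$ times the Gram determinant of the monomials, which is positive. This contradicts thinness.
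\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compact}]
Take $N$ from Lemma~\ref{lem:ramsey}. Let $\rho_n$ be the empirical distribution of the vectors $(m_e(\alpha_j))_{j\le N}$ over $e\in E_n$. By the ergodic theorem, $\rho_n$ converges almost surely to a random measure $\rho$, and $d(\alpha_i,\alpha_j)=\int|x_i-x_j|\,d\rho$.

By Lemma~\ref{lem:BK}, Corollary~\ref{cor:three} applies almost surely to every triple of distinct edges. Apply it to three independent uniform edges of $E_n$, and use \eqref{eq:factor}. We find that the integral of the absolute value of each $8\times8$ minor against $\rho_n^{\otimes3}$ tends to zero in mean. So $\rho$ is almost surely thin, and Lemma~\ref{lem:ramsey} finishes the proof.
\end{proof}

We will use the theorem in the following form. Let $\cB_r(\alpha)$ be the open ball of radius $r$ for the pseudometric $d$. For a probability measure $\nu$ on pure states, let $\lambda_r(\nu)$ be the $\nu$-essential infimum of $\nu(\cB_r(\alpha))$.

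\begin{corollary}\label{cor:balls}
Let $\nu$ be a random probability measure on the pure states for $J$, with $(J,\nu)$ stationary. Then $\lambda_r(\nu)>0$ almost surely, for every $r>0$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:compact} to independent samples from $\nu$. Almost surely, there is a largest $k$ such that the $k$-tuples with mutual distances at least $r/2$ have positive $\nu^{\otimes k}$-measure. By Fubini's theorem, for some such tuple the balls of radius $r/2$ around its members cover a set of full $\nu$-measure. If $\alpha$ lies in one of these balls, then $\cB_r(\alpha)$ contains that ball. So $\lambda_r(\nu)$ is at least the smallest nonzero mass of these $k$ balls.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:pure}}\label{sec:proofpure}
\subsubsection*{From single bonds to all correlations}
Let $J'$ be an independent copy of $J$. By \eqref{eq:meta}, for $h=J'_S-J_S$ the pair $(J+h,\Gamma^h)$ has the same law as the metastate $(J,\Gamma)$.

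\begin{lemma}\label{lem:resample}
Let $\alpha,\alpha'$ be random states for $J$, with $J'$ independent of $(J,\alpha,\alpha')$. Suppose that almost surely $m_e(\alpha^h)=m_e(\alpha'^h)$ for all edges $e$ and all $h=J'_S-J_S$ with $S$ finite. Then $\alpha=\alpha'$ almost surely.
\end{lemma}
\begin{proof}
Adding an edge $e$ to $S$ multiplies $\alpha(e^{h\cdot\eps})$ by
\[
\cosh(J'_e-J_e)+m_e(\alpha^h)\sinh(J'_e-J_e).
\]
By induction, $\alpha(e^{h\cdot\eps})=\alpha'(e^{h\cdot\eps})$ for all $S$. Let $T$ be finite. Given $(J,\alpha,\alpha')$, with positive probability $J'_e\ne J_e$ for all $e\in T$. On this event the functions $e^{h\cdot\eps}$ with $S\subset T$ span all functions of $(\eps_e)_{e\in T}$.
\end{proof}

\subsubsection*{Stochastic stability}
\begin{proof}[Proof of Theorem~\ref{thm:pure}]
Write $\nu=\nu_\Gamma$, and sample $\alpha$ from $\nu$. Fix $R$ so large that the law of $J_e$ conditioned on $[-R,R]$ is not a point mass. Independently for each edge, let $J''_e$ be a new sample from this conditional law if $|J_e|\le R$, and let $J''_e=J_e$ otherwise. The pair $(J_e,J''_e)$ is exchangeable. Let $S$ be finite and $h=J''_S-J_S$. By \eqref{eq:meta}, $(J+h,\Gamma^h)$ has the law of $(J,\Gamma)$. Moreover,
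\begin{equation}\label{eq:zero}
\Ex\log\Gamma(e^{h\cdot\eps})=0.
\end{equation}
Indeed, the logarithm is bounded, and it equals
\[
\log\Gamma^{-J_S}(e^{J''_S\cdot\eps})-\log\Gamma^{-J_S}(e^{J_S\cdot\eps}),
\]
which changes sign when $J_S$ and $J''_S$ are exchanged.

Put
\[
\phi_e(\alpha)=\log\big(\cosh(J''_e-J_e)+m_e(\alpha)\sinh(J''_e-J_e)\big).
\]
This is a Lipschitz function of $m_e(\alpha)$, with a constant $C=C(R)$. By Jensen's inequality and \eqref{eq:zero} for $S=\{e\}$, we have $\Ex\phi_e(\alpha)\le0$. Equality holds only if $m_e$ is almost surely $\nu$-a.e.\ constant on the event $J''_e\ne J_e$. The number $\phi=\Ex\Av_n\phi_e(\alpha)$ does not depend on $n$. We claim that $\phi\ge0$.

Fix $r>0$ and an integer $k$. Let $S=\{e_1,\dots,e_k\}$ consist of independent uniform edges of $E_n$. Define
\[
\nu'(d\alpha')=\frac{\alpha'(e^{h\cdot\eps})}{\Gamma(e^{h\cdot\eps})}\,\nu(d\alpha'),\qquad X=\log\frac{\nu'(\cB_r(\alpha))}{\nu(\cB_r(\alpha))}.
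\]
By \eqref{eq:local}, the map $\alpha'\mapsto\alpha'^h$ preserves $d$. So $\lambda_r(\nu')=\lambda_r(\nu_{\Gamma^h})$ has the same law as $\lambda_r(\nu)$. The measures $\nu$ and $\nu'$ are equivalent, and hence $X\ge\log\lambda_r(\nu')$ almost surely. Also $X\ge-4Rk$. By Corollary~\ref{cor:balls} and dominated convergence,
\begin{equation}\label{eq:lower}
\frac{\Ex X}{k}\ge-\Ex\min\Big(\frac1k\log\frac1{\lambda_r(\nu)},\,4R\Big)\longrightarrow0\qquad\text{as }k\to\infty.
\end{equation}
This lower bound does not depend on $n$.

For an upper bound, sample $\alpha'$ from $\nu$ conditioned on $\cB_r(\alpha)$, and let $\Ex'$ be the expectation over $\alpha'$ alone. The triple $(J,\alpha,\alpha')$ is stationary. By \eqref{eq:zero} and \eqref{eq:factor}, as $n\to\infty$ with $k$ fixed,
\[
\Ex X=\Ex\log\Ex'\alpha'(e^{h\cdot\eps})=\Ex\log\Ex'\exp\Big(\sum_{i=1}^k\phi_{e_i}(\alpha')\Big)+o(1).
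\]
Now use the bound $\phi_e(\alpha')\le\phi_e(\alpha)+C|m_e(\alpha')-m_e(\alpha)|$ and Jensen's inequality. This gives
\[
\Ex X\le k\phi+\log\Ex\Big[\big(\Av_ne^{C|m_e(\alpha')-m_e(\alpha)|}\big)^k\Big]+o(1).
\]
There is a constant $C'$ with $e^{Ct}\le1+C't$ on $[0,2]$. Since $d(\alpha,\alpha')<r$, it follows that $\limsup_n\Ex X\le k(\phi+C'r)$. Compare this with \eqref{eq:lower}, let $k\to\infty$, and then let $r\to0$. The claim follows.

Thus $\Ex\phi_e(\alpha)=0$ for every $e$. Given $(J,\Gamma)$ with $|J_e|\le R$, the event $J''_e\ne J_e$ has positive probability, and $R$ can be arbitrarily large. So almost surely each $m_e$ is $\nu_\Gamma$-a.e.\ constant. By equality in law, the same holds for $\nu_{\Gamma^h}$ with $h=J'_S-J_S$. Hence two independent samples from $\nu_\Gamma$ satisfy the hypothesis of Lemma~\ref{lem:resample}. They coincide almost surely, which means that $\Gamma$ is pure.
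\end{proof}

\subsection{Proof of Theorem~\ref{thm:unique}}\label{sec:proofunique}
Let $(J,\Gamma)$ be a metastate. Let $\Gamma_1,\Gamma_2$ be copies of $\Gamma$ that are independent given $J$. They are pure by Theorem~\ref{thm:pure}. Property \eqref{eq:meta} says that the conditional law of $\Gamma^{-J_S}$ given $J$ does not depend on $J_S$. So $J_S$ is independent of $(J-J_S,\Gamma_1^{-J_S},\Gamma_2^{-J_S})$.

For small $\tau>0$ we can write $J=\tilde J+\tau g$, where $\tilde J$ and $g$ are independent i.i.d.\ fields and $g_e$ is standard Gaussian. We take $(\tilde J,g)$ independent of the states given $J$. Put
\[
\cF_S=\sigma\big(\tilde J,\ (g_e)_{e\notin S},\ \Gamma_1^{-J_S},\ \Gamma_2^{-J_S}\big),\qquad\cF=\bigcap_{S\text{ finite}}\cF_S .
\]
The $\sigma$-fields $\cF_S$ decrease as $S$ grows, $\cF$ is invariant under translations, and $g_S$ is independent of $\cF_S$. For a bounded function $\varphi(J)$,
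\begin{equation}\label{eq:tau}
\big\|\varphi-\Ex[\varphi\mid\cF]\big\|_2\le\big\|\varphi-\Ex[\varphi\mid\tilde J]\big\|_2\longrightarrow0\qquad\text{as }\tau\to0.
\end{equation}
The convergence follows by approximating $\varphi$ with bounded continuous functions of finitely many couplings.

\subsubsection*{An Imry-Ma lemma}
\begin{lemma}\label{lem:IM}
Let $(J,\Gamma')$ be a stationary state in which $\Gamma'$ is a function of $J$. Then $\Ex[m_e(\Gamma_i)\mid\cF]=\Ex[m_e(\Gamma')\mid\cF]$ for all $e$ and for $i=1,2$.
\end{lemma}
\begin{proof}
The field $f_e=\Ex[m_e(\Gamma')-m_e(\Gamma_i)\mid\cF]$ is stationary and bounded by two. Fix $t>0$. Let $h_e=tf_e/n$ for $e\in E_n$, and let $h$ vanish elsewhere.

Let $b_n$ be the sum of $|J_e|$ over the edges that leave $\Lambda_n$. Under any state, the law of the spins in $\Lambda_n$ has a density between $e^{-2b_n}$ and $e^{2b_n}$ with respect to the measure with free boundary conditions. Together with Jensen's inequality and convexity, this gives
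\begin{equation}\label{eq:IM}
h\cdot m(\Gamma')\le\log\Gamma'(e^{h\cdot\eps})\le\log\Gamma_i(e^{h\cdot\eps})+4b_n\le h\cdot m(\Gamma_i^h)+4b_n .
\end{equation}

The vector $h$ is $\cF_{E_n}$-measurable. Given $\cF_{E_n}$, the state $\Gamma_i$ is a function of the standard Gaussian vector $g_{E_n}$, and $\Gamma_i^h$ is the same function evaluated at $g_{E_n}+h/\tau$. Therefore
\[
\Ex\Av_nf_em_e(\Gamma_i^h)=\Ex[Y_nL_n],
\]
where
\[
Y_n=\Av_nf_em_e(\Gamma_i),\qquad L_n=\exp\Big(\frac{h\cdot g}{\tau}-\frac{|h|^2}{2\tau^2}\Big).
\]
We have $\Ex[L_n\mid\cF_{E_n}]=1$. Since $|h|^2\le4t^2|E_n|/n^2$, the sequence $L_n$ is bounded in $L^2$. By the ergodic theorem, $Y_n$ converges almost surely and in $L^2$ to a limit $Y$. By \eqref{eq:local}, this limit does not change when $\Gamma_i$ is replaced with $\Gamma_i^{-J_S}$. So $Y$ is $\cF$-measurable, and $\Ex[Y_nL_n]\to\Ex Y=\Ex Y_n$.

Taking expectations in \eqref{eq:IM}, we get
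\[
\frac{t|E_n|}{n^2}\big(\Ex\Av_nf_e^2+o(1)\big)\le\frac{4\,\Ex b_n}{n}.
\]
The right-hand side is bounded by a constant that does not depend on $t$, and $|E_n|/n^2\to8$. Letting $n\to\infty$ and then $t\to\infty$ shows that $f=0$.
\end{proof}

\subsubsection*{Metastates are deterministic}
\begin{lemma}\label{lem:det}
Almost surely $\Gamma_1=\Gamma_2$. Thus $\Gamma$ is a function of $J$.
\end{lemma}
\begin{proof}
Let $\bar m_e=\Ex[m_e(\Gamma)\mid J]$ be the bond means of the state $\Ex[\Gamma\mid J]$. Put
\[
q_{ij}=\lim_{n\to\infty}\Av_nm_e(\Gamma_i)m_e(\Gamma_j),\qquad q=\lim_{n\to\infty}\Av_n\bar m_e^2 .
\]
The number $q$ is constant by ergodicity of $J$, and $\Ex q_{12}=q$. By \eqref{eq:local}, $q_{12}$ is $\cF$-measurable. We first show that $q_{12}\ge q$ almost surely.

Given $\cF_S$, we have $\tau m_e(\Gamma_i)=\partial_e\Phi_i(g_S)$ for $e\in S$, where
\[
\Phi_i(g_S)=\log\Gamma_i^{-J_S}\big(e^{(\tilde J_S+\tau g_S)\cdot\eps}\big).
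\]
This is a convex function whose first and second derivatives are bounded. Let $g'$ be an independent copy of $g$. The Gaussian covariance formula, applied conditionally on $\cF_S$, gives
\[
\sum_{e\in S}\operatorname{Cov}(\partial_e\Phi_1,\partial_e\Phi_2)=\int_0^1\Ex\operatorname{tr}\Big(\nabla^2\Phi_1(g_S)\,\nabla^2\Phi_2\big(sg_S+\sqrt{1-s^2}\,g'_S\big)\Big)ds\ge0,
\]
because both Hessians are positive semidefinite. (This is the mechanism behind Hu's inequality \cite{Hu}.) For $S=E_n$ we obtain
\begin{equation}\label{eq:hu}
\Ex\big[\Av_nm_e(\Gamma_1)m_e(\Gamma_2)\mid\cF_{E_n}\big]\ge\Av_n\Ex[m_e(\Gamma_1)\mid\cF_{E_n}]\;\Ex[m_e(\Gamma_2)\mid\cF_{E_n}].
\end{equation}

The left-hand side converges in $L^1$ to $q_{12}$. Suppose that $e$ is at distance at least $\ell$ from the boundary of $\Lambda_n$. By reverse martingale convergence and stationarity, the $L^2$ distance between $\Ex[m_e(\Gamma_i)\mid\cF_{E_n}]$ and $\Ex[m_e(\Gamma_i)\mid\cF]$ is bounded by a quantity that depends only on $\ell$ and tends to zero as $\ell\to\infty$. By Lemma~\ref{lem:IM}, $\Ex[m_e(\Gamma_i)\mid\cF]=\Ex[\bar m_e\mid\cF]$. So \eqref{eq:hu} yields
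\[
q_{12}\ge\lim_{n\to\infty}\Av_n\Ex[\bar m_e\mid\cF]^2\qquad\text{almost surely}.
\]
By \eqref{eq:tau}, the right-hand side tends to $q$ in $L^1$ as $\tau\to0$. Hence $q_{12}\ge q$. Since $\Ex q_{12}=q$, we conclude that $q_{12}=q$ almost surely.

Now apply Corollary~\ref{cor:balls} to the conditional law of $\Gamma$ given $J$. It shows that, given $(J,\Gamma_1)$, the event $d(\Gamma_1,\Gamma_2)<r$ has positive probability. On this event $|q_{11}-q_{12}|<r$. As $r$ is arbitrary, $q_{11}=q$ almost surely, and likewise $q_{22}=q$. Therefore
\[
\Ex\Av_n\big(m_e(\Gamma_1)-m_e(\Gamma_2)\big)^2=\Ex(q_{11}-2q_{12}+q_{22})=0 .
\]
For $h=J'_S-J_S$, the triple $(J+h,\Gamma_1^h,\Gamma_2^h)$ has the same law as $(J,\Gamma_1,\Gamma_2)$. So Lemma~\ref{lem:resample} gives $\Gamma_1=\Gamma_2$.
\end{proof}

\subsubsection*{Unique continuation}
It remains to treat stationary states that need not satisfy \eqref{eq:meta}. The local relations in the next proof are a form of s-holomorphicity; compare the proof of \cite[Theorem 2.1]{Lis}.

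\begin{lemma}\label{lem:UC}
Let $D$ be a random antisymmetric matrix indexed by the vertices of $F$, with $(J,D)$ stationary. Suppose that $KD=0$, that $D$ has rank at most two, and that $D(u,v)=0$ for every long edge $uv$ dual to an edge of $\Z^2$. Then $D=0$ almost surely.
\end{lemma}
\begin{proof}
On the event $D\ne0$, write $D(u,v)=\det(a(u),a(v))$. Here $a$ is an $\R^2$-valued solution of $Ka=0$ whose values span $\R^2$. It is determined by $D$ up to the action of $SL_2(\R)$.

\emph{Corner vectors.} To the short edge $uu'$ of a triangle $\{u,u',u''\}$ attach the vector $a(u)+a(u')-a(u'')$. Let $uv$ be a long edge of weight $w$, oriented from $u$ to $v$, and put $p=a(u)$ and $p'=a(v)$. Let $(u,u_1,u_2)$ and $(v,v_1,v_2)$ be the two triangles, listed clockwise. The equation $Ka=0$ at $u$ and at $v$ reads
\[
a(u_1)-a(u_2)=-wp',\qquad a(v_1)-a(v_2)=wp.
\]
The short edges $uu_1$, $vv_2$, $vv_1$, $uu_2$ surround $uv$ in this cyclic order, and the first two lie on the same side of it. They carry the vectors
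\begin{equation}\label{eq:corner}
p-wp',\qquad p'-wp,\qquad p'+wp,\qquad p+wp'.
\end{equation}
For a diagonal we have $w=1$, so the two vectors on the same side agree up to sign. We thus obtain a vector $c$, defined up to sign, at each corner of each face of $\Z^2$.

The \emph{medial lattice} has the edges of $\Z^2$ as its vertices and the corners as its edges. It is a rotated square lattice. A corner is \emph{null} if $c=0$, and a medial vertex is \emph{active} if $(p,p')\ne(0,0)$. By hypothesis $p$ and $p'$ are parallel. So the four corner vectors of an active vertex lie on one line through the origin, which we call its \emph{type}. Almost surely $w\neq1$ for all edges of $\Z^2$, and then any two of the linear forms \eqref{eq:corner} are independent. Hence an active vertex has at most one null corner, and its other corners lead to active vertices of the same type. If it does have a null corner, then by \eqref{eq:corner} the lengths of the two corner vectors next to the null one are in the ratio
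\begin{equation}\label{eq:ratio}
\big|(1-w^2)/2w\big|^{\pm1}=|\sinh2J_e|^{\pm1}.
\end{equation}
The exponent depends only on the positions of the corners.

\emph{Two parallel lines.} At least two types occur. Indeed, each triangle has two vertices on long edges dual to edges of $\Z^2$, and $Ka=0$ expresses the value of $a$ at the third vertex through values on such long edges. With only one type, the values of $a$ would not span $\R^2$.

Let $\cR$ be the set of active vertices of a given type. Each vertex of $\cR$ has at least three neighbours in $\cR$, so all components of $\cR$ are infinite. For the same reason, a vertex with two neighbours in a component of the complement of $\cR$ belongs to that component. A connected subset of the square lattice with this closure property is a product of two intervals. Since the complement of $\cR$ contains the vertices of another type, one of these rectangles is infinite. It is not the whole lattice, so it has an infinite side. Along this side runs a half-line of vertices of $\cR$, all of which have a null corner on the same side.

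By Poincar\'e recurrence, almost surely all vertices of the full medial line are then active and have a null corner on that side. The corners along the line are not null, so the whole line lies in $\cR$. We apply this to two different types and obtain two lines. They are disjoint, and hence parallel.

\emph{A random walk.} Suppose that $\Pb(D\ne0)>0$. Then there are two deterministic parallel medial lines, each with a chosen side, for which the above situation has positive probability. Call this event $A$. It is invariant under the translation $\theta$ by the period of the lines. Fix corners $x$ and $y$, one on each line, and let
\[
\Delta_j=\big|\det\big(c(\theta^jx),c(\theta^jy)\big)\big|.
\]
This is the absolute value of a linear combination of entries of $D$, and the sequence $(\Delta_j)$ is stationary. On $A$ it is positive, because the types differ. So the variables $\log(\Delta_j/\Delta_0)$, restricted to $A$, are tight.

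On the other hand, \eqref{eq:ratio} shows that on $A$ the variable $\log(\Delta_j/\Delta_0)$ is a sum of $4j$ terms $\pm\log|\sinh2J_e|$, with deterministic signs and distinct deterministic edges. This is a random walk with non-degenerate i.i.d.\ steps. The probability that it lies in a given bounded interval tends to zero as $j\to\infty$. This contradicts $\Pb(A)>0$.
\end{proof}

\subsubsection*{Conclusion}
\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Take any metastate. By Theorem~\ref{thm:pure} and Lemma~\ref{lem:det}, it has the form $(J,\mu_J)$ with $\mu=\mu_J$ pure. Let $(J,\Gamma'')$ be an arbitrary stationary state, and put $\Gamma'=\Ex[\Gamma''\mid J]$. Lemma~\ref{lem:IM} and \eqref{eq:tau} give $m_e(\Gamma')=m_e(\mu)$ almost surely, for all $e\in E$.

For a pure state $\alpha$, put $D_\alpha=G^\alpha-G^\mu$, and let
\[
D=G^{\Gamma'}-G^\mu=\int D_\alpha\,\nu_{\Gamma'}(d\alpha).
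\]
If $\alpha$ and $\alpha'$ are independent samples from $\nu_{\Gamma'}$, then $(J,\mu,\alpha,\alpha')$ is stationary. By Lemma~\ref{lem:BK}, the matrices $D_\alpha$, $D_{\alpha'}$ and $D_\alpha-D_{\alpha'}$ have rank at most two, and so $D_\alpha\wedge D_{\alpha'}=0$. Integrating over $\alpha$ and $\alpha'$ gives $D\wedge D=0$. We also have $KD=0$. By \eqref{eq:diag}, $D$ vanishes on the long edges dual to the edges of $\Z^2$. Lemma~\ref{lem:UC} now gives $D=0$.

By \eqref{eq:affine},
\[
\int\exp(G^\alpha)\,\nu_{\Gamma'}(d\alpha)=\exp(G^\mu)\wedge(1+D)=\exp(G^\mu).
\]
In view of \eqref{eq:stat}, the states $\Gamma'$ and $\mu$ give the same law to the bond variables. Hence $\Ex[\Gamma''\mid J]=\mu_J$. Since $\mu_J$ is an extreme point of the set of states, $\Gamma''=\mu_J$ almost surely.
\end{proof}

\end{document}
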